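\documentclass[parskip=full, twoside=false]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Satz}{Theorem}[section]
\newtheorem{Prop}[Satz]{Proposition}
\newtheorem{Lem}[Satz]{Lemma}
\newtheorem{Kor}[Satz]{Corollary}
\newtheorem*{Satz*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Satz]{Definition}
\newtheorem{Bem}[Satz]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\del}{\partial}
\newcommand{\upd}{\mathrm{d}}
\newcommand{\dvol}{\mathrm{dvol}}
\newcommand{\PSC}{\mathcal{R}^{>}}
\newcommand{\Rinv}{\mathcal{R}^{\mathrm{inv}}}
\newcommand{\DEC}{\mathcal{I}^{>}}
\newcommand{\WDEC}{\mathcal{I}^{\geq}}
\newcommand{\CMC}{\mathrm{CMC}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
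\newcommand{\cP}{\mathcal{P}}
\renewcommand{\epsilon}{\varepsilon}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\KO}{KO}

\begin{document}
\title{The Space of Initial Data Sets with Strict Dominant Energy Condition is an Infinite Loop Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $n \geq 5$, and consider the space of all initial data sets $(g,k)$ on $M$ that strictly satisfy the dominant energy condition.
Earlier work used index theory to separate two of its path-components, those of big bang and big crunch data, and to detect homotopy classes coming from positive scalar curvature.
We prove that the whole space is an infinite loop space, and that its homotopy type depends only on $n$ and on the normal $2$-type of $M$.
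Neither a spin structure nor a metric of positive scalar curvature is required.
In particular, the path-components form an abelian group and are all homotopy equivalent.
On every spin manifold of dimension at least $6$, each of them has infinitely many non-trivial homotopy groups.
We also show that constant mean curvature data do not capture the homotopy type, which answers a question of Gicquaud and Glöckle for the dominant energy condition.
\end{abstract}

\section{Introduction}
Positive scalar curvature (psc) is one of the few curvature conditions for which the space of all solutions on a given manifold has become accessible to algebraic topology.
In general relativity it is the time-symmetric case of a condition on \emph{initial data sets}.
These are pairs $(g,k)$ of a Riemannian metric and a symmetric $2$-tensor on an $n$-manifold $M$, thought of as the first and second fundamental form of a spacelike hypersurface.
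Their energy density and momentum density are
\begin{equation} \label{eq:CE}
	\rho = \tfrac12\left(\scal^{g} + (\tr k)^2 - \|k\|^2\right), \qquad j = \div k - \upd \tr k.
\end{equation}
The \emph{dominant energy condition} (dec) requires $\rho \geq \|j\|$.
For closed $M$ we write $\WDEC(M)$ for the $C^\infty$-space of initial data sets satisfying it, and $\DEC(M)$ for the subspace where $\rho > \|j\|$.

Unlike the space $\PSC(M)$ of psc metrics, $\DEC(M)$ is never empty.
It has a path-component $C^+$ containing the rapidly expanding data $(g, \tau g)$, $\tau \gg 0$, and a path-component $C^-$ containing $(g,-\tau g)$.
These model slices near a big bang and a big crunch.
Every psc metric $g$ yields a path $t \mapsto (g,tg)$ between the two, which gives a map $\Phi \colon S\PSC(M) \to \DEC(M)$ from the suspension.
Glöckle showed that $C^+ \neq C^-$ if $M$ is spin and either has non-zero $\alpha$-index \cite{G1} or is enlargeable \cite{G2}.
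He also proved in \cite{G1} that $\Phi$ sends the homotopy classes of psc metrics found by Botvinnik, Ebert and Randal-Williams \cite{BER} to non-trivial classes.
Ammann and Glöckle \cite{AG} carried this over to $\WDEC(M)$, and Gicquaud and Glöckle \cite{GG} to vacuum data.

All of these results concern the image of $\Phi$, which consists of data with constant mean curvature (CMC).
They leave open what the rest of the space looks like.
For an enlargeable manifold such as the torus, they provide two points and no higher homotopy at all.
Gicquaud and Glöckle ask whether the CMC data already carry the full homotopy type \cite[Sec.~1]{GG}.

For psc metrics, some structural results are available.
The surgery theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY1} holds in families by work of Chernysh \cite{Ch}, cf.~\cite{EF}.
Walsh \cite{Wa} showed that the component of the round metric in $\PSC(S^n)$ is an $n$-fold loop space.
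Ebert and Randal-Williams \cite{ERW} proved for $n \geq 6$ that it is an infinite loop space, as are certain other spaces of so-called stable metrics.
Ebert and Wiemeler \cite{EW} conjectured that for $n \geq 5$ the homotopy type of a non-empty $\PSC(M)$ depends only on the normal $2$-type of $M$.
They proved this for simply connected spin manifolds, among other cases.
Here, two manifolds have the \emph{same normal $2$-type} if their stable normal bundles are pulled back from the same stable bundle along $2$-connected maps.
For connected spin manifolds this means that the fundamental groups are isomorphic.

We show that for initial data sets both statements hold for the entire space and for every manifold of dimension at least $5$.

\begin{Satz*}[Theorem~\ref{Thm:Main}]
Let $M$ be a closed connected manifold of dimension $n \geq 5$.
Then $\DEC(M)$ is weakly equivalent to an infinite loop space which, up to equivalence, depends only on $n$ and the normal $2$-type of $M$.
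In the abelian group $\pi_0(\DEC(M))$ we have $C^+ = 0$ and $[g,k] + [g,-k] = C^-$ for all $(g,k)$.
\end{Satz*}

Thus all path-components of $\DEC(M)$ have the same homotopy type.
The obstructions of \cite{G1,G2} do not influence this homotopy type; they say that one distinguished element $C^-$ of the group of components is non-zero.
Every simply connected spin manifold satisfies $\DEC(M) \simeq \DEC(S^n)$, whether it admits a psc metric or not.
For an arbitrary spin manifold of dimension $n \geq 6$ we obtain $\pi_l(\DEC(M),x) \neq 0$ at every base point $x$ whenever $n+l \equiv 0,1,2,4 \bmod 8$ (Corollary~\ref{Cor:Spin}).
We also deduce that the inclusion of the CMC data into $\WDEC(M)$ is in general not a weak equivalence, for instance on $S^n$ with $n \geq 6$ (Corollary~\ref{Cor:CMC}).
We do not compute the infinite loop space completely, and we do not treat vacuum data.

The proof has three ingredients.
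First, we allow the mean curvature to become $+\infty$ at a controlled rate and forget the data wherever this has happened.
Such blow-up is familiar from Gromov's $\mu$-bubbles \cite{Gr} and from the shielding of Lesourd, Unger and Yau \cite{LUY}.
The resulting \emph{partial} initial data sets have a support, and two of them can be added when their supports are disjoint.

Second, a conformal change in the spirit of \cite{SY1} removes any submanifold of codimension at least $3$ from the support.
Supports can therefore be made essentially $2$-dimensional.
For $n \geq 5$, general position then gives the dependence on the $2$-type and turns the partial sum into a special $\Gamma$-space in the sense of Segal \cite{Se}.
Segal's machine is also the source of the infinite loop structures in \cite{ERW}.

Third, we need inverses, and this is the analytic part.
We deform an arbitrary element of $\DEC(M)$, within $\DEC(M)$, to a pair $(g,\tau g)$ whose expanding and contracting regions are separated by a very wide wall of positive scalar curvature.
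The deformation builds on Jang's equation \cite{Ja} and on the identity of Schoen and Yau \cite{SY2}.
It uses graphs in static spacetimes, as Bray and Khuri do \cite{BK}.
Like Brendle and Wang \cite{BW}, we work with a smooth solution of a regularized equation, so there is no upper bound on the dimension.
The additional point here is that the energy condition is preserved along an entire path.

Section~\ref{Sec:Partial} introduces partial initial data sets, and Section~\ref{Sec:Exc} treats excision and the sum.
The deformation is constructed in Section~\ref{Sec:Jang}, with one calculation deferred to the appendix.
Section~\ref{Sec:Main} contains the proof of the main theorem and its consequences.

\section{Initial data sets and partial initial data sets} \label{Sec:Partial}
Throughout, $n \geq 3$, $m = n-1$ and $\Delta = \div \nabla$.
Replacing $k$ by $k + \varphi g$ for a function $\varphi$ changes $\rho$ into $\rho + m \varphi \tr k + \frac{nm}{2}\varphi^2$ and $j$ into $j - m\,\upd \varphi$.
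For an initial data set $(g,k)$ and a function $r$ we therefore put
\[
	\E(g,k,r) = r^2 \rho + m r \tr k + \tfrac{nm}{2} - \|r^2 j + m\, \upd r\|.
\]
Where $r > 0$, the inequality $\E > 0$ is the strict dec for $(g, k + r^{-1} g)$.
Where $r = 0$, it says $\|\upd r\| < \frac n2$.

\begin{Def}
Let $X$ be an $n$-manifold without boundary and $T$ a compact polyhedron.
A \emph{$T$-family of partial initial data sets} on $X$ is represented by triples $(g_t,k_t,r_t)$ on $X$, depending continuously on $t \in T$ in the weak $C^\infty$-topology, such that the \emph{support}
\[
	A = \{(x,t) \in X \times T \mid r_t(x) \geq 0\}
\]
is compact and $\E > 0$ on $A$.
Two representatives are identified if they have the same support and agree on a neighborhood of it.
We denote by $\F(X)$ the simplicial set whose $q$-simplices are the families over the standard $q$-simplex.
For a compact manifold $N$ with boundary we put $\F(N) = \F(\inte N)$.
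\end{Def}

It suffices to specify a family near its support, since it can be extended with a cut-off function.
Hence families can be glued along finite covers of $T$ by subpolyhedra.
As they can also be pulled back along continuous maps, $\F(X)$ is a Kan complex, and maps from finite simplicial complexes into it are the same as families.
We will treat it like a space.
In particular, a subcomplex $\F'$ of the same kind is weakly equivalent to $\F(X)$ if every family over a disc $D$ that lies in $\F'$ over $\del D$ can be deformed, through such families, into $\F'$.

For open $O \subseteq X$ we identify $\F(O)$ with the families supported in $O$.
This makes $\F$ a covariant functor for open embeddings, and isotopies induce homotopies.
Two $T$-families $x$ and $y$ with disjoint supports have a union $x \sqcup y$, which agrees with each of them near its support.
The family $\emptyset$ with empty support is neutral for this operation.

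For $\epsilon > 0$ choose a smooth function $\beta$ with $0 \leq \beta' \leq 1$ and $\beta(t) = \max(t,0)$ for $|t| \geq \epsilon$.
We will use the smoothings
\[
	{\max}_\epsilon(r,s) = s + \beta(r-s) \geq \max(r,s), \qquad {\min}_\epsilon(r,s) = r - \beta(r-s) \leq \min(r,s).
\]

\begin{Lem} \label{Lem:Comp}
For closed $M$ there is a weak equivalence $\DEC(M) \simeq \F(M)$, under which a triple $(g,k,r)$ with $r > 0$ corresponds to $(g, k + r^{-1}g)$ and $C^+$ corresponds to the component of $\emptyset$.
\end{Lem}
\begin{proof}
Let $\F' \subseteq \F(M)$ consist of the families with $r > 0$ everywhere.
The map $(g,k,r) \mapsto ((g,k+r^{-1}g),r)$ identifies it with the singular complex of $\DEC(M) \times C^\infty(M,\R_{>0})$, and the second factor is contractible.

Consider a $D$-family $(g,k,r)$ lying in $\F'$ over $\del D$.
By compactness there is $c > 0$ such that, for all small $\epsilon$, we have $r > 2\epsilon$ over $\del D$ and $\|\upd r\| \leq \frac n2 - c$ wherever $|r| \leq 2\epsilon$.
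Put $r_s = \max_\epsilon(r,s)$, where $s$ increases from a very negative value to $\epsilon$.
Nothing changes where $r > 2\epsilon$.
At the other points of the support of $r_s$ we have $0 \leq r_s \leq 2\epsilon$.
If $\upd r_s = \beta'(r-s)\,\upd r$ is non-zero at such a point, then $r \geq r_s - \epsilon \geq -\epsilon$.
Hence $\|\upd r_s\| \leq \frac n2 - c$ and $\E(g,k,r_s) \geq mc - O(\epsilon) > 0$.
The homotopy ends in $\F'$ and is stationary over $\del D$.

For the last assertion, use the path $(g,0,r)$ in which the constant $r$ decreases from a small positive value to $-1$.
\end{proof}

\section{An excision theorem for partial initial data sets} \label{Sec:Exc}
The aim of this section is to show that $\F(X)$ only sees the $2$-skeleton of $X$.
The geometric input is the following counterpart of the surgery theorem for families of psc metrics.

\begin{Satz}[Excision] \label{Thm:Exc}
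Let $S \subseteq X$ be a properly embedded submanifold of codimension at least $3$.
Then $\F(X \setminus S) \to \F(X)$ is a weak equivalence.
\end{Satz}
\begin{proof}
Let $(g,k,r)$ be a family with support $A$; we may take the metrics to be complete.
It suffices to deform it to a family whose support misses $S$ in such a way that the support always stays inside $A$.
We work on a compact neighborhood of $A$, where all constants are uniform in the parameter.

Let $d_S$ be the $g$-distance to $S$.
For small $d_0 > 0$, the function $d_S^2$ is smooth on $\{d_S \leq 2d_0\}$, depends continuously on the parameter and satisfies $\frac12 \Delta d_S^2 \geq 3 - \frac{1}{2n}$.
For $0 < \eta \leq d_0$ put $z = (d_S^2 + \eta^2)^{1/2}$.
Then $\|\upd z\| \leq 1$ and
\[
	-\Delta z^{-m/n} = \tfrac mn z^{-m/n-2} \left( \tfrac12 \Delta d_S^2 - \left(3 - \tfrac1n\right) d_S^2 z^{-2} \right) \geq c z^{-m/n-2}, \qquad c = \tfrac{m}{2n^2}.
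\]
Let $\psi$ be a cut-off function equal to $1$ on $[0,d_0]$ and supported in $[0,2d_0)$.
For $\mu \geq 0$ define $u \geq 0$ by $e^{mu} = 1 + \mu \psi(d_S) z^{-m/n}$, and put $\theta = e^{-u}$ and $\zeta = 1 - \theta^m$.
The pair $(g',k') = (e^{2u} g, e^u k)$ has densities $\theta^2(\rho + G)$ and $\theta(j + m\,k(\nabla u, -))$, where
\[
	G = -m \Delta u - \tfrac{m(m-1)}{2} \|\upd u\|^2 = -e^{-mu} \Delta e^{mu} + \tfrac{mn}{2} \|\upd u\|^2 .
\]
On $\{d_S \leq d_0\}$ we have
\begin{equation} \label{eq:G}
	\upd u = -\frac{\zeta}{n} \frac{\upd z}{z}, \qquad G \geq \frac{c\zeta}{z^2} + \frac{m \zeta^2}{2n} \frac{\|\upd z\|^2}{z^2}.
\end{equation}
For any function $\ell$ it follows from the definition of $\E$ that
\begin{equation} \label{eq:Econf}
\begin{aligned}
	\E(g',k',\ell) &\geq \E_\theta(\ell) + \theta^2 \ell^2 \left(G - m \|k\| \|\upd u\|\right), \\
	\E_\theta(\ell) &\coloneqq \theta^2 \ell^2 \rho + m \theta \ell \tr k + \tfrac{nm}{2} - \|\theta^2 \ell^2 j + m \theta\, \upd \ell\|.
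\end{aligned}
\end{equation}

\emph{Step 1: the conformal change.}
Regard $\E_\theta(r)$ as a continuous function on $A \times [0,1]$, with $\theta$ as an independent variable.
It is positive if $\theta = 1$, if $\theta = 0$ and if $r = 0$.
By compactness there is $C_0$ with $\E_\theta(r) + C_0 (1 - \theta^m) \theta^2 r^2 > 0$ on $A \times [0,1]$.
We choose $d_0$ so small that $c z^{-2} - \|k\| z^{-1} \geq C_0$ whenever $z \leq 2 d_0$.
Then \eqref{eq:G} and \eqref{eq:Econf} give $\E(g',k',r) > 0$ on $A \cap \{d_S \leq d_0\}$ for all $\mu$ and $\eta$.
On $\{d_S \geq d_0\}$ we have $u \to 0$ in $C^2$ as $\mu \to 0$, uniformly in $\eta$.
Hence there is $\mu_0 > 0$, independent of $\eta$, such that $(g',k',r)$ for $\mu \in [0,\mu_0]$ is a homotopy with support $A$.
We now fix $\mu = \mu_0$.

\emph{Step 2: cutting out $S$.}
For $0 < z_0 \leq 2\eta$ put $y = \frac12 \log(z/z_0)$ and $\ell = e^u z y$ on $\{z \leq d_0\}$.
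Then $\theta\,\upd \ell = ((1 - \frac\zeta n) y + \frac12)\, \upd z$.
Where $y \geq 0$, we obtain from \eqref{eq:G} and \eqref{eq:Econf}, with $\xi = y \|\upd z\|$,
\[
	\E(g',k',\ell) \geq m \left( \frac{\zeta^2 \xi^2}{2n} - \left(1 - \frac{\zeta}{n}\right) \xi + \frac m2 \right) + (c\zeta - Cz) y^2 - Czy .
\]
The constant $C$ does not depend on $\eta$ or $z_0$.
As $z \to 0$ we have $\zeta \to 1$.
The large bracket is at least $\frac m2 - \frac{(n-\zeta)^2}{2n\zeta^2}$, which tends to $\frac{m}{2n}$, and the remaining terms are bounded below by $-O(z^2)$.
So there is $z_1 \in (0,d_0]$, independent of $\eta$ and $z_0$, with $\E(g',k',\ell) > 0$ on $\{z \leq z_1,\ \ell \geq 0\}$.

Fix $\eta < z_1/4$ so small that $\ell > 1 + \max r$ on $\{z_1/2 \leq z \leq z_1\}$ for all $z_0 \leq 2\eta$.
Since $z \geq \eta$, the same inequality holds on all of $\{z \leq z_1\}$ when $z_0$ is very small.
Let $z_0$ increase from such a value to $2\eta$, and replace $r$ by $r' = \min_\epsilon(r,\ell)$ on $\{z \leq z_1\}$.
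Where $r' \geq 0$, both $r$ and $\ell$ are non-negative and satisfy $\E > 0$.
Moreover, either $r'$ locally equals one of them, or it is $2\epsilon$-close to both and $\upd r'$ is a convex combination of $\upd r$ and $\upd \ell$.
As $\E$ is concave in $\upd r$, compactness gives $\E(g',k',r') > 0$ on $\{r' \geq 0\}$ for small $\epsilon$.
At the end of this homotopy $r' \leq \ell < 0$ on $S$, because $z = \eta < z_0$ there.
\end{proof}

\begin{Kor} \label{Cor:Handles}
If the compact $n$-manifold $N'$ is obtained from $N$ by attaching a collar and handles of index at least $3$, then $\F(N) \to \F(N')$ is a weak equivalence.
\end{Kor}
\begin{proof}
By induction we may assume that there is at most one handle.
Its open cocore $S$ has codimension at least $3$.
A downward gradient flow preserves $\inte N$ and moves every compact subset of $\inte N' \setminus S$ into it.
Hence $\F(N) \simeq \F(\inte N' \setminus S)$, and Theorem~\ref{Thm:Exc} applies.
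\end{proof}

A map is \emph{$2$-connected} if it is bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$, for all base points.

\begin{Satz} \label{Thm:2conn}
Let $n \geq 5$ and let $O \subseteq X$ be open with $2$-connected inclusion.
Then $\F(O) \to \F(X)$ is a weak equivalence.
\end{Satz}
\begin{proof}
Let $x$ be a $D$-family on $X$ that is supported in $O$ over $\del D$.
Choose a compact $n$-dimensional submanifold $N \subseteq O$ whose interior contains the supports over $\del D$.
By Corollary~\ref{Cor:Handles} we may assume, after a homotopy, that $N$ consists of handles of index at most $2$.
In the same way, after a homotopy relative to $\del D$, all supports lie in the interior of some $N' \subseteq X$ that is obtained from $N$ by attaching handles of index at most $2$, in increasing order.
Note that $N$ has a $2$-dimensional spine.
Since $n \geq 5$, generic maps from complexes of dimension at most $2$ miss the spine, and they can then be pushed out of $\inte N$ by a deformation inside $N$.

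Consider the first additional handle $h$, and suppose that it has index $0$ or $1$.
Its core is homotopic into $O$ relative to its boundary, and the homotopy can be taken in $X \setminus \inte N$.
By general position it can be replaced by an isotopy.
Shrinking $h$ towards its core, we obtain an ambient isotopy that fixes $x$ over $\del D$ and moves $N \cup h$ into $O$.
We apply it to $x$ and $N'$ and take the image of $N \cup h$ as the new $N$.
Repeating this, we may assume that $N' = N \cup h_1 \cup \dots \cup h_l$ with disjoint $2$-handles $h_i$.

A parallel copy of the core of $h_i$ is homotopic, relative to its boundary, to a disc in $O \setminus \inte N$.
By general position these discs are embedded, disjoint from each other and disjoint from all cores.
After shrinking the $h_i$, we can thicken the discs to $2$-handles $h_i' \subseteq O$ on $N$ that miss all $h_i$.
Put
\[
	N_1 = N \cup \bigcup\nolimits_i h_i' \subseteq O, \qquad N_2 = N_1 \cup \bigcup\nolimits_i h_i \supseteq N'.
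\]
The attaching circles of the $h_i$ bound disjoint discs in $\del N_1$, which run parallel to the cores of the $h_i'$.
Together with the cores of the $h_i$ they form $2$-spheres that are null-homotopic in $X$.
Their normal bundles are stably trivial of rank at least $3$, hence trivial.
So $N_2$ is a boundary connected sum of $N_1$ with $l$ copies of $S^2 \times D^{n-2}$.
Attaching $l$ cancelling $3$-handles abstractly gives a manifold $N_3$ that is $N_1$ with a collar.
By Corollary~\ref{Cor:Handles}, both $\F(N_1) \to \F(N_3)$ and $\F(N_2) \to \F(N_3)$ are weak equivalences, and hence so is $\F(N_1) \to \F(N_2)$.
Thus $x$ can be deformed into $\F(N_1) \subseteq \F(O)$ relative to $\del D$.
\end{proof}

Next we show that requiring disjoint supports is no restriction up to homotopy.
Let $\F^{(l)}(X) \subseteq \F(X)^l$ consist of the $l$-tuples of families with pairwise disjoint supports.

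\begin{Prop} \label{Prop:Segal}
For $n \geq 5$, the inclusion $\F^{(l)}(X) \to \F(X)^l$ is a weak equivalence.
\end{Prop}
\begin{proof}
Let $(x_1, \dots, x_l)$ be a $D$-family whose supports are disjoint over $\del D$.
Choose a smooth triangulation $K$ of $X$ and a triangulation of $\del D$.
For a closed simplex $e$ of $\del D$ let $P_i^e$ be the smallest subcomplex of $K$ containing the supports of $x_i$ over $e$.
If the triangulations are fine enough, then $P_1^e, \dots, P_l^e$ are disjoint for each $e$.
Let $Q_i^e$ be the $2$-skeleton of $P_i^e$.

Take $l$ copies $Z_1, \dots, Z_l$ of the $2$-skeleton of the cell complex $K \times [0,1]$, and glue them along $K^{(2)} \times \{0\}$.
As $n \geq 5$, the projection of this $2$-complex to $X$ is homotopic, relative to $K^{(2)} \times \{0\}$, to a proper PL embedding.
We identify the complex with its image.
Let $G_i \subseteq L_i^e \subseteq Z_i$ be the $2$-skeleta of
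\[
	K \times \{1\} \quad \subseteq \quad P_i^e \times [0,1] \cup K \times \{1\}.
\]
Then $Q_i^e \subseteq L_i^e$, the complexes $L_1^e, \dots, L_l^e$ are disjoint for each $e$, and the inclusions of $G_i$ and $L_i^e$ into $X$ are $2$-connected.

Subdivide $K$ so that all these sets become subcomplexes.
For a subcomplex $L$ let $O(L)$ be its open star in the next barycentric subdivision.
It deformation retracts to $L$, and disjoint subcomplexes have disjoint stars.
By Theorem~\ref{Thm:2conn}, the inclusions
\[
	\F(O(Q_i^e)) \subseteq \F(O(P_i^e)) \qquad \text{and} \qquad \F(O(G_i)) \subseteq \F(O(L_i^e)) \subseteq \F(X)
\]
are weak equivalences.
All of these complexes increase with $e$.
By induction over the skeleta of $\del D$, we can therefore deform $x_i|_{\del D}$ so that over each $e$ it stays in $\F(O(P_i^e))$ and ends in $\F(O(Q_i^e))$.
A second such deformation stays in $\F(O(L_i^e))$ and ends in $\F(O(G_i))$.
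We perform the first deformation for all $i$ and then the second one for all $i$, so that the supports remain disjoint.

Over $\del D$ the family now lies in $\prod_i \F(O(G_i)) \subseteq \F^{(l)}(X)$.
The inclusion of this product into $\F(X)^l$ is a weak equivalence, so the whole family can be deformed into it relative to $\del D$.
\end{proof}

In particular, for $n \geq 5$ the set $\pi_0(\F(X))$ is an abelian monoid with $[x] + [y] = [x \sqcup y]$ and neutral element $[\emptyset]$.

\section{A deformation to umbilic initial data sets} \label{Sec:Jang}
In this section $M$ is closed and connected.
To construct inverses in the monoid $\pi_0(\F(M))$ we need the following normal form, which holds in all dimensions $n \geq 3$.

\begin{Satz} \label{Thm:Jang}
There is a constant $\lambda_0 \geq 2\sqrt n$, depending only on $n$, with the following property.
Let $(g,k)$ satisfy $\rho - \|j\| \geq \delta > 0$.
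For every sufficiently small $\epsilon > 0$ there are a metric $\gamma$ and functions $u, \chi$ on $M$ such that:
\begin{enumerate}
\item $|\chi| \leq \max|\tr^g k|$ and $\|\upd \chi\|_\gamma \leq \epsilon$.
\item For every function $\phi$, the densities of the initial data set $U(\phi) = (e^{2u} \gamma, \frac1m e^u \phi \gamma)$ satisfy
\[
	e^{2u}(\rho - \|j\|) \geq \delta - n \chi^2 + \tfrac14 \phi^2 - \|\upd \phi\|_\gamma .
\]
\item $U(\lambda_0 \chi)$ lies in the same path-component of $\DEC(M)$ as $(g,k)$.
\end{enumerate}
\end{Satz}

We begin with a version of Jang's equation.
For a function $f$ put
\[
	\gamma = g + \upd f^2, \qquad p = \|\upd f\|_\gamma < 1, \qquad W = \sqrt{1 - p^2}, \qquad A = W \operatorname{Hess}^g f.
\]
The graph of $f$ has induced metric $\gamma$ in $(M \times \R, g + \upd t^2)$ and induced metric $g$ in the spacetime $(M \times \R, \gamma - \upd t^2)$.
In both cases its second fundamental form is $A$.

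\begin{Lem} \label{Lem:Jang}
For each $\epsilon > 0$ there is a unique smooth $f$ with
\begin{equation} \label{eq:Jang}
	\tr^\gamma (A - k) = \epsilon f W,
\end{equation}
and it satisfies $|\epsilon f| \leq \max |\tr^g k|$.
\end{Lem}
This differs from the capillary equation of \cite{SY2} by the factor $W$, which will be essential below.
\begin{proof}
After division by $W$, the equation reads $\gamma^{ab}(\nabla^g_a \nabla^g_b f - (1 + \|\upd f\|_g^2)^{1/2} k_{ab}) = \epsilon f$.
The maximum principle gives uniqueness, the bound on $\epsilon f$ and invertibility of the linearization.
We apply the continuity method to the tensors $sk$, $s \in [0,1]$, starting from $f = 0$.
By \cite[Thm.~13.6]{GT} and Schauder theory, only a gradient bound is needed.
We obtain it as in \cite{Ko}.

Let $N$ be the upward unit normal of the graph in the Riemannian product.
The mean curvature $H = s(\tr^g k - k(N,N)) + \epsilon f W$ is bounded.
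With respect to $\gamma$ we have the standard identities $\Delta f = HW$, $\upd W = -A(\nabla f, -)$ and
\[
	\Delta W = -\left(\|A\|^2 + \ric(N,N)\right) W - \upd H(\nabla f).
\]
As a vector in $M \times \R$, the gradient $\nabla f = \del_t - WN$ has $M$-component of length at most $W$, and the derivative of $N$ along it has length $\|\upd W\|$.
Hence $|\upd H(\nabla f)| \leq C(W + \|\upd W\|)$, and so $\Delta W \leq C(W + \|\upd W\|)$.
For a constant $\Lambda > 0$, at a minimum of $\log W - \Lambda f$ this gives $0 \leq C(1 + \Lambda) - \Lambda^2 p^2$.
For large $\Lambda$ we conclude that $W \geq \frac12$ at this point.
Thus $W \geq \frac12 e^{-\Lambda (\max f - \min f)}$ everywhere, which bounds $\|\upd f\|_g$.
\end{proof}

From now on $f$ is this solution, and norms, traces and derivatives refer to $\gamma$ unless stated otherwise.
We put $\kappa = \frac{m-1}{m}$.

Let $0 < \sigma \leq 1$ be a function on $M$, and write $v = \log \sigma$ and $u = -v/m$.
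The graph of $f$ is spacelike in the static spacetime
\[
	\left(M \times \R,\ \overline g = e^{2u}(\gamma - \sigma^2 \upd t^2)\right).
\]
Let $(g_\sigma, A_\sigma)$ be its induced initial data set and $e_0$ its future unit normal.
A symmetric $2$-tensor $\Pi$ determines a symmetric $2$-tensor $P$ by
\begin{equation} \label{eq:Pi}
	\left(P^{ab} - (\tr P)\, g_\sigma^{ab}\right) \dvol^{g_\sigma} = e^{-2u}\, \Pi^{ab}\, \dvol^\gamma,
\end{equation}
where the left hand side is formed with $g_\sigma$.
We will consider the initial data sets $(g_\sigma, A_\sigma + P)$.
For $Y \in TM$ decompose $\del_t + Y = N e_0 + X$, with a number $N$ and $X$ tangent to the graph.
Using the densities of $(g_\sigma, A_\sigma + P)$, define
\[
	\cP_{\sigma,\Pi}(Y)\, \dvol^\gamma = (N \rho + j(X))\, \dvol^{g_\sigma}.
\]
The strict dec holds if and only if $\cP_{\sigma,\Pi}(Y) > 0$ whenever $\|Y\| \leq \sigma$.

At each point write $\nabla f = p \nu$ with a unit vector $\nu$, which is arbitrary if $p = 0$.
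We split vectors as $z = z_\nu \nu + z^\top$.
Let $a = \Pi(\nu,\nu)$ and $b = \Pi(\nu)^\top$, and let $\mathring\Pi$ be the trace-free part of the restriction of $\Pi$ to $\nu^\perp$.
The following formulas are proved in the appendix.

\begin{Lem} \label{Lem:Formula}
Put $\Theta = \nabla v - \sigma^2 \Pi(\nabla f)$ and
\[
	E_\sigma(\Pi) = \left(\tfrac nm - \kappa \sigma^2 p^2\right) a^2 - \tfrac2m a \tr \Pi + 2\|b\|^2 + (1 - \sigma^2 p^2)^{-1} \|\mathring\Pi\|^2 .
\]
Then
\begin{equation} \label{eq:P}
\begin{aligned}
	\cP_{\sigma,\Pi}(Y) = {}& \tfrac12 \scal^\gamma + \Ein^\gamma(\nabla f, Y) + (\div \Pi)(Y) + \div \Theta \\
	&- \tfrac12 (1 - Y(f)) \left(\kappa \|\upd v\|^2 + \sigma^2 E_\sigma(\Pi)\right) + Y(v) \left(\tfrac1m \tr \Pi - \kappa\, \upd f(\Theta)\right).
\end{aligned}
\end{equation}
For $\sigma \equiv 1$ we have moreover $\tr^\gamma P = -W(\frac1m \tr \Pi + \kappa p^2 a)$ and $N \dvol^g = (1 - Y(f))\, \dvol^\gamma$.
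\end{Lem}

The given pair $(g,k)$ corresponds to $\sigma \equiv 1$ and to the tensor $\Pi_1$ for which $P = k - A$.
Put
\[
	\chi = -\tfrac mn \epsilon f, \qquad \Pi_0 = \Pi_1 + \chi \gamma,
\]
and write $a_1$ and $a_0 = a_1 + \chi$ for the respective values of $a$.
Then $\chi$ satisfies assertion~1 of Theorem~\ref{Thm:Jang}, and by Lemma~\ref{Lem:Formula} equation \eqref{eq:Jang} becomes
\begin{equation} \label{eq:Jang2}
	\tfrac1m \tr \Pi_0 = -\kappa p^2 a_1 .
\end{equation}
Let $\sigma_0 \in (0,1)$ be a small constant depending only on $n$, to be fixed below, with $\sigma_0^{-1/m} \geq 2 \sqrt n$.
Choose a smooth function $\lambda$ on $[0,\infty)$ that is equal to a constant $\lambda_0$ near $0$ and satisfies
\[
	\lambda(\sigma) = \sigma^{-1/m} \text{ for } \sigma \geq \sigma_0, \qquad -\tfrac1m \lambda \leq \sigma \lambda' \leq 0 .
\]
Then $\lambda \geq \sigma_0^{-1/m}$ on $[0,\sigma_0]$, and on $[0,1]$ we have $\lambda \geq 1$ and $\lambda - \sigma \leq C_1 (1 - \sigma)$ with $C_1 = C_1(n)$.
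Given the function $\sigma$, we choose
\[
	\phi = \lambda(\sigma) \chi, \qquad \Pi = \Pi_0 - \sigma^{-1} \phi\, \gamma .
\]
For $\sigma \equiv 1$ this returns $\Pi_1$.
The vector field $\Theta$ differs from its value for $\sigma \equiv 1$ by
\[
	\Xi = \nabla v + V(\sigma), \qquad V(\sigma) = (1 - \sigma^2)\, \Pi_0(\nabla f) - (1 - \sigma \lambda(\sigma))\, \chi \nabla f .
\]
The functions $\sigma$ along our path will be the solutions of
\begin{equation} \label{eq:FP}
	\div(\sigma^{-\kappa}\, \Xi) = 0 .
\end{equation}

\begin{Lem} \label{Lem:FP}
For each $s \geq 0$, equation \eqref{eq:FP} has a unique smooth positive solution for which $\omega_s = \sigma^{-\kappa}$ has mean value $1+s$.
It depends continuously on $s$, and $\omega_s \geq 1 = \omega_0$.
As $s \to \infty$, the functions $\omega_s/(1+s)$ converge in $C^\infty$ to a positive function.
\end{Lem}
\begin{proof}
For a smooth vector field $Z$ consider $L\eta = \Delta \eta - \div(\eta Z)$.
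By the maximum principle, the kernel of $L^* = \Delta + Z$ consists of the constants, and its image contains no positive function.
So the image of $L$ consists of the functions of mean value zero, and its kernel is spanned by one function that does not change sign.

In terms of $\omega = \sigma^{-\kappa}$, equation \eqref{eq:FP} reads
\[
	\Delta \omega = \div B(\omega), \qquad B(\omega) = \kappa\, \omega\, V(\omega^{-1/\kappa}).
\]
It is solved by $\omega \equiv 1$, since $V(1) = 0$.
The linearization is an operator of the form $L$, so the set of $s$ for which there is a solution is open.
The difference of two solutions lies in the kernel of such an operator as well.
This gives uniqueness and $\omega_s \geq 1$.

For $\eta = \omega_s - 1$ the vector field is $Z = B(\omega_s)/(\omega_s - 1)$, which is bounded independently of $s$.
The Harnack inequality \cite[Thm.~8.20]{GT} yields $C^{-1} s \leq \omega_s - 1 \leq Cs$.
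Thus $\hat\omega = \omega_s/(1+s)$ lies between two fixed positive constants.
It solves
\[
	\Delta \hat\omega = \kappa \div\left(\hat\omega\, V\left((1+s)^{-1/\kappa} \hat\omega^{-1/\kappa}\right)\right).
\]
As $V$ is smooth up to $\sigma = 0$, elliptic regularity bounds all derivatives of $\hat\omega$ uniformly in $s$.
This proves existence for all $s$.
Every limit for $s \to \infty$ is the unique solution of mean value $1$ of the linear equation $\Delta \hat\omega = \kappa \div(\hat\omega V(0))$, which proves convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Jang}]
\emph{Step 1: the main inequality.}
Let $\sigma \leq 1$ solve \eqref{eq:FP} and let $\|Y\| \leq \sigma$.
Write $w = 1 - \sigma^2$, $z = \nabla v$ and $y = pY$, so that $Y(f) = y_\nu$.
We have $a = a_0 - \phi/\sigma$ and
\[
	V_\nu = p(a_1 - \sigma^2 a) = p(w a_0 - \chi + \sigma \phi), \qquad V^\top = p w b .
\]
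By \eqref{eq:Jang2}, $\frac1m \tr \Pi = -\kappa p^2 a_1 - \frac nm \phi/\sigma$.
Hence
\[
	E_\sigma(\Pi) = \tfrac nm \left(a_0^2 - \sigma^{-2} \phi^2\right) + \kappa p^2 (2 a a_1 - \sigma^2 a^2) + 2\|b\|^2 + (1 - \sigma^2 p^2)^{-1} \|\mathring\Pi\|^2 .
\]
The tensors $b$ and $\mathring\Pi$ do not depend on $\sigma$.
Discarding a non-negative multiple of $\|\mathring\Pi\|^2$, we find
\[
	E_1(\Pi_1) - \sigma^2 E_\sigma(\Pi) \geq \tfrac nm (w a_0^2 + \phi^2 - \chi^2) + \kappa V_\nu^2 + 2w\|b\|^2 .
\]
For the other terms in \eqref{eq:P} we use
\begin{align*}
	\div \Pi - \div \Pi_1 &= \upd \chi - \sigma^{-1} \upd \phi + \sigma^{-1} \phi\, \upd v, \\
	\tfrac1m \tr \Pi - \kappa\, \upd f(\Theta) &= -\tfrac nm \sigma^{-1} \phi - \kappa p\, \Xi_\nu, \\
	\div \Xi &= \kappa \langle \Xi, z \rangle,
\end{align*}
the last line being \eqref{eq:FP}.
Subtracting the two instances of \eqref{eq:P} and inserting $\upd \phi = \lambda\, \upd \chi + \sigma \lambda' \chi\, \upd v$ gives
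\begin{equation} \label{eq:Main}
	\cP_{\sigma,\Pi}(Y) \geq \cP_{1,\Pi_1}(Y) + Q - (\lambda - \sigma) \|\upd \chi\| - \left(\sigma \lambda' + \tfrac1m \lambda\right) |\chi| \|z\|,
\end{equation}
where $Q = S + (1 - y_\nu) \frac{n}{2m} (w a_0^2 + \phi^2 - \chi^2)$ and
\begin{align*}
	S &= \kappa \langle \Xi, z \rangle - \kappa\, \Xi_\nu \langle y, z \rangle + (1 - y_\nu) \left( \tfrac\kappa2 V_\nu^2 - \tfrac\kappa2 \|z\|^2 + w \|b\|^2 \right) \\
	&= \tfrac\kappa2 \left( (1 - y_\nu) \Xi_\nu^2 - 2\, \Xi_\nu \langle y^\top, z^\top \rangle + (1 + y_\nu) \|z^\top\|^2 \right) + \kappa p w \langle b, z^\top \rangle + (1 - y_\nu) w \|b\|^2 .
\end{align*}
The second form uses $\Xi = z + V$.
Minimizing over $\Xi_\nu$ and using $1 - \|y\|^2 \geq w$ and $\kappa < 1$, we get
\[
	S \geq w \left( \frac{\kappa \|z^\top\|^2}{2(1 - y_\nu)} - \kappa \|b\| \|z^\top\| + (1 - y_\nu) \|b\|^2 \right) \geq 0 .
\]
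Since $\lambda \geq 1$, it follows that $Q \geq 0$.

\emph{Step 2: the strict dec is preserved.}
The last term in \eqref{eq:Main} vanishes where $\sigma \geq \sigma_0$, and elsewhere its absolute value is at most $\frac1m |\phi| \|z\|$.
Substituting $\chi = \phi/\lambda$, we regard $Q - \frac1m |\phi| \|z\|$ as a function of $(z,b,a_0,\phi)$.
It is homogeneous of degree $2$ and depends continuously on the parameters $p \in [0,1]$, $y$, $\sigma$ and $1/\lambda$.
When the last three vanish, $\Xi_\nu = z_\nu + p a_0$.
For every real number $\alpha$ we have
\begin{equation} \label{eq:Squares}
	\tfrac\kappa2 (z_\nu + p \alpha)^2 + \tfrac\kappa2 \alpha^2 \geq \tfrac\kappa4 z_\nu^2, \qquad
	\tfrac\kappa2 \|z^\top\|^2 + \kappa p \langle b, z^\top \rangle + \kappa \|b\|^2 \geq \tfrac\kappa4 \|z^\top\|^2 .
\end{equation}
As $\frac{n}{2m} - \frac\kappa2 = 1 - \kappa = \frac1m$, the function is then at least
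\[
	\tfrac\kappa4 \|z\|^2 - \tfrac1m |\phi| \|z\| + \tfrac{n}{2m} \phi^2 + \tfrac1m \left(a_0^2 + \|b\|^2\right).
\]
This is positive away from the origin, because $m^2 > 3$.
By compactness we can fix $\sigma_0 = \sigma_0(n)$ so small that $Q \geq \frac1m |\phi| \|z\|$ wherever $\sigma \leq \sigma_0$.

By assumption, $\cP_{1,\Pi_1}(Y) \geq \delta (1 - y_\nu) > \delta(1 - \sigma)$.
So \eqref{eq:Main} gives
\[
	\cP_{\sigma,\Pi}(Y) > (\delta - C_1 \epsilon)(1 - \sigma) \geq 0
\]
for $\epsilon \leq \delta/C_1$.
Thus Lemma~\ref{Lem:FP} provides a path $s \mapsto (g_\sigma, A_\sigma + P)$ in $\DEC(M)$ that starts at $(g,k)$.

\emph{Step 3: the end of the path.}
Put $c = (1+s)^{-1/(m\kappa)}$ and rescale the path to $(c^2 g_\sigma, c(A_\sigma + P))$, which preserves the strict dec.
By Lemma~\ref{Lem:FP}, $\hat\sigma = c^{-m} \sigma$ converges smoothly to a positive function as $s \to \infty$.
Hence $\sigma \to 0$ in $C^\infty$, and $\hat u = u + \log c$ converges to a function $u_\infty$.
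The pair $(c^2 g_\sigma, cA_\sigma)$ is induced on the graph of $c^m f$ by $e^{2\hat u}(\gamma - \hat\sigma^2 \upd t^2)$, so it tends to $(e^{2u_\infty} \gamma, 0)$.
Since $\sigma \Pi \to -\lambda_0 \chi \gamma$, we read off from \eqref{eq:Pi} that $cP \to \frac1m e^{u_\infty} \lambda_0 \chi \gamma$.
So the path converges to $U(\lambda_0 \chi)$, where $U$ is formed with $u_\infty$.

We now pass to the limit in \eqref{eq:Main} for $Y = 0$.
In this case the two error terms are absent, as they arose from terms linear in $Y$.
Write $u = u_\infty$, $v = -mu$ and $z = \nabla v$.
By \eqref{eq:P}, the left hand side tends to
\[
	\tfrac12 \scal^\gamma + \Delta v - \tfrac\kappa2 \|z\|^2 + \tfrac{n}{2m} \lambda_0^2 \chi^2 = \tfrac12 e^{2u} \scal^{e^{2u}\gamma} + \tfrac{n}{2m} \lambda_0^2 \chi^2 .
\]
On the right we have $\Xi_\nu \to z_\nu + p a_1$, and
\[
	\tfrac{n}{2m}(a_0^2 - \chi^2) = \tfrac\kappa2 a_1^2 + \tfrac1m (a_1^2 + n a_1 \chi) \geq \tfrac\kappa2 a_1^2 - n \chi^2 .
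\]
Together with \eqref{eq:Squares} this yields $\frac12 e^{2u} \scal^{e^{2u}\gamma} \geq \delta - n\chi^2 + \frac\kappa4 \|z\|^2$.
For an arbitrary function $\phi$, the densities of $U(\phi)$ therefore satisfy
\begin{align*}
	e^{2u}(\rho - \|j\|) &= \tfrac12 e^{2u} \scal^{e^{2u}\gamma} + \tfrac{n}{2m} \phi^2 - \left\|\upd \phi + \tfrac1m \phi\, \upd v\right\|_\gamma \\
	&\geq \delta - n \chi^2 + \left(\tfrac{n}{2m} - \tfrac{1}{m(m-1)}\right) \phi^2 - \|\upd \phi\|_\gamma .
\end{align*}
The coefficient of $\phi^2$ is at least $\frac14$, which proves assertion~2.
Since $\lambda_0^2 \geq 4n$, it follows that the endpoint $U(\lambda_0 \chi)$ lies in $\DEC(M)$ when $\lambda_0 \epsilon < \delta$.
This proves assertion~3.
\end{proof}

\begin{Bem}
For fixed $\epsilon$, the solutions in Lemmata~\ref{Lem:Jang} and~\ref{Lem:FP} are unique and the estimates are locally uniform in $(g,k)$.
So the path depends continuously on $(g,k)$.
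Consequently, every map from a compact space to $\DEC(M)$ is homotopic to a map into the pairs $(g, \tau g)$ with $\tau \in C^\infty(M)$.
\end{Bem}

The region where $|\chi|$ is small becomes arbitrarily wide with respect to $\gamma$ as $\epsilon \to 0$.
This leaves room for the mean curvature to rise to $+\infty$ and return, which is the idea behind the next statement.
We identify $\pi_0(\DEC(M))$ with $\pi_0(\F(M))$ by Lemma~\ref{Lem:Comp}.

\begin{Prop} \label{Prop:Rev}
For $n \geq 5$ and every $(g,k) \in \DEC(M)$ we have $[g,k] + [g,-k] = C^-$.
\end{Prop}
\begin{proof}
With $\delta$ as in Theorem~\ref{Thm:Jang}, put $t_0 = \sqrt{\delta/(2n)}$.
Fix $t_1 > \max(t_0, \max|\tr^g k|)$ and let $J = [-t_1,t_1]$.
The set
\[
	Z = \left\{ (t,a) \in J \times \left(-\tfrac\pi2, \tfrac\pi2\right) \;\middle|\; \tfrac\delta2 + \tfrac14 \tan^2 a \leq n t^2 \right\}
\]
is compact, so it lies in $J \times (-\bar a, \bar a)$ for some $\bar a < \frac\pi2$.
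Its slice $Z_t$ is empty for $|t| < t_0$ and a symmetric interval otherwise.
We call a smooth function $\alpha \colon J \to (-\frac\pi2, \pi)$ \emph{admissible} if its graph misses $Z$.

The function $q(a) = \tan a - (\frac\pi2 - a)^{-1}$ is smooth on $(-\frac\pi2, \pi)$.
For admissible $\alpha$ and $\gamma, u, \chi$ as in Theorem~\ref{Thm:Jang}, consider the triple
\[
	x_\alpha = \left( e^{2u} \gamma,\ \tfrac1m e^u q(\alpha(\chi))\, \gamma,\ r \right), \qquad r = m e^u \left(\tfrac\pi2 - \alpha(\chi)\right).
\]
Where $r > 0$, it represents $U(\phi)$ with $\phi = \tan \alpha(\chi)$.
There we have
\[
	\delta - n\chi^2 + \tfrac14 \phi^2 \geq c (1 + \phi^2), \qquad \|\upd \phi\|_\gamma \leq \epsilon (1 + \phi^2) \max|\alpha'|,
\]
with $c > 0$ depending only on $n$, $\delta$ and $t_1$.
Where $r = 0$, the norm of $\upd r$ with respect to $e^{2u}\gamma$ is at most $m \epsilon \max|\alpha'|$.
Hence a compact family of admissible functions defines a family in $\F(M)$ once $\epsilon$ is small.
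The functions below do not depend on $\epsilon$, so we may choose $\epsilon$ last.

Choose $\alpha_1 \colon J \to [-\bar a, 2]$ with $\alpha_1(t) = -\bar a$ for $t \leq -t_0/2$ and $\alpha_1(t) = 2$ for $t \geq -t_0/4$.
Put $\alpha_2(t) = \alpha_1(-t)$ and $\alpha_0 = \min(\alpha_1, \alpha_2)$.
These functions are smooth and admissible.
Since $2 > \frac\pi2$, we have $x_{\alpha_0} = x_{\alpha_1} \sqcup x_{\alpha_2}$.
Now consider the linear homotopies from $\alpha_1$ to $\arctan(\lambda_0 t)$, from $\alpha_2$ to $-\arctan(\lambda_0 t)$, and from $\alpha_0$ to the constant $-\bar a$.
Their endpoints are admissible because $\lambda_0^2 \geq 4n$.
For $|t| \geq t_0$ the two ends of each homotopy lie on the same side of $Z_t$, so all intermediate functions are admissible too.
We conclude that
\[
	[U(\lambda_0 \chi)] + [U(-\lambda_0 \chi)] = [U(-\tan \bar a)].
\]
The first summand is $[g,k]$.
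The second is $[g,-k]$, as reversing the sign of the second fundamental form preserves $\DEC(M)$.
The right hand side is represented by a pair $(g', -\tau g')$ with a function $\tau > 0$.
Adding a large constant to $\tau$ and then deforming it linearly to a constant shows that this pair lies in $C^-$.
\end{proof}

\section{Infinite loop space structure for initial data sets} \label{Sec:Main}
We recall the recognition principle that we use.
A \emph{$\Gamma$-space} is a functor $\mathbf{A}$ from the pointed sets $l_+ = \{0, \dots, l\}$ to pointed simplicial sets with $\mathbf{A}(0_+) = *$.
It is \emph{special} if the canonical maps $\mathbf{A}(l_+) \to \mathbf{A}(1_+)^l$ are weak equivalences.
In this case $\pi_0(\mathbf{A}(1_+))$ is an abelian monoid.

\begin{Satz}[Segal \cite{Se}, cf.~{\cite[Thm.~4.2]{BF}}] \label{Thm:Segal}
If $\mathbf{A}$ is a special $\Gamma$-space and $\pi_0(\mathbf{A}(1_+))$ is a group, then $\mathbf{A}(1_+)$ is the zeroth space of a connective $\Omega$-spectrum that depends functorially on $\mathbf{A}$.
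\end{Satz}

To compare different manifolds we use the following standard thickening argument.

\begin{Lem} \label{Lem:Common}
Let $K$ be a finite connected $2$-complex and let $f_i \colon K \to M_i$, $i = 0,1$, be maps to manifolds of dimension $n \geq 5$.
Assume that $f_0^* TM_0$ and $f_1^* TM_1$ are stably isomorphic.
Then there is an $n$-manifold $O \simeq K$ with open embeddings $O \to M_i$ in the homotopy classes of the $f_i$.
\end{Lem}
\begin{proof}
Deform $f_0$ to a PL embedding and let $O_0 \subseteq M_0$ be an open regular neighborhood.
Stably isomorphic bundles of rank $n$ over a $2$-complex are isomorphic.
So $O_0 \simeq K \to M_1$ is covered by an isomorphism of tangent bundles.
As $O_0$ is an open manifold, this map is homotopic to a local diffeomorphism $\iota$ \cite{Ph}.
Approximate $\iota|_K$ closely by a PL embedding into $M_1$.
This embedding lifts along $\iota$ to a map close to the inclusion of $K$, and the lift extends to an open embedding of a small open regular neighborhood $O \subseteq M_1$ into $O_0$.
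\end{proof}

\begin{Satz}[Main Theorem] \label{Thm:Main}
Let $M$ be a closed connected manifold of dimension $n \geq 5$.
\begin{enumerate}
\item $\DEC(M)$ is weakly equivalent to an infinite loop space.
In its group of path-components, $C^+ = 0$ and $[g,k] + [g,-k] = C^-$ for all $(g,k) \in \DEC(M)$.
\item If $M'$ is a closed connected $n$-manifold of the same normal $2$-type, then $\DEC(M)$ and $\DEC(M')$ are equivalent as infinite loop spaces.
\end{enumerate}
\end{Satz}
\begin{proof}
For an $n$-manifold $X$, we define a $\Gamma$-space by $l_+ \mapsto \F^{(l)}(X)$.
A pointed map $\varphi$ sends $(x_i)$ to the tuple whose $i'$-th entry is the union of all $x_i$ with $\varphi(i) = i'$.
It is special by Proposition~\ref{Prop:Segal}.
Open embeddings induce maps of $\Gamma$-spaces, and by Theorem~\ref{Thm:2conn} the $2$-connected ones induce weak equivalences.

We show that the monoid $\pi_0(\F(M))$ is a group.
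If $M$ has a psc metric $g$, then the path $t \mapsto (g,tg)$ and Lemma~\ref{Lem:Comp} give $C^- = C^+ = 0$.
By Proposition~\ref{Prop:Rev} every element then has an inverse.
In general, let $N \subseteq M$ be the union of the handles of index at most $2$ in an ordered handle decomposition, and let $\hat M = \del(N \times [0,1])$ be its double.
Both $M$ and $\hat M$ arise from $N$ by attaching handles of index at least $3$, since $n - 2 \geq 3$.
So the monoids $\pi_0(\F(M))$, $\pi_0(\F(N))$ and $\pi_0(\F(\hat M))$ are isomorphic.
On the other hand, $\hat M$ is obtained from a union of spheres by surgeries of codimension at least $n-1$.
It therefore has a psc metric \cite{GL,SY1}, and the first case applies.
Assertion~1 now follows from Theorem~\ref{Thm:Segal}, Lemma~\ref{Lem:Comp} and Proposition~\ref{Prop:Rev}.

For assertion~2, let $M \to B \leftarrow M'$ be $2$-connected maps along which one stable bundle pulls back to the two normal bundles.
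Their homotopy pullback $B'$ maps $2$-connectedly to $M$ and $M'$.
Lift the inclusion of a finite $2$-skeleton $K_0 \subseteq M$ to $B'$.
The resulting map $K_0 \to M'$ is an isomorphism on $\pi_1$ between finite complexes.
Hence its cokernel on $\pi_2$ is finitely generated over the group ring.
Wedging finitely many $2$-spheres in $B'$ onto $K_0$, we obtain a finite $2$-complex $K \to B'$ that maps $2$-connectedly to both $M$ and $M'$.
Lemma~\ref{Lem:Common} gives $2$-connected open embeddings $M \leftarrow O \to M'$.
They induce weak equivalences of $\Gamma$-spaces.
\end{proof}

In particular, at most two homotopy types occur for simply connected manifolds of a fixed dimension $n \geq 5$.
They are represented by $S^n$ and by the non-trivial $S^{n-2}$-bundle over $S^2$.
Moreover, by \cite{G2}, the space $\DEC(M)$ is disconnected as soon as $M$ is spin and has the fundamental group of some enlargeable spin $n$-manifold, even if $M$ itself has a psc metric.

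For the remaining consequences we use the following known facts about a closed spin manifold $M$ of dimension $n \geq 6$ with a psc metric $g_0$.
Hitchin's index difference \cite{Hi} is induced by a map $\Rinv(M) \to \Omega^{\infty+n+1}\KO$, where $\Rinv(M) \supseteq \PSC(M)$ is the open set of metrics with invertible Dirac operator.
For $l \geq 1$, the resulting map $\pi_{l-1}(\PSC(M),g_0) \to \KO_{n+l}$ is non-trivial whenever its target is non-zero \cite{BER}.
By the main theorem of \cite{G1}, it factors through $\pi_l(\DEC(M),(g_0,0))$ by way of suspension and $\Phi$.

\begin{Kor} \label{Cor:Spin}
Let $M$ be a closed connected spin manifold of dimension $n \geq 6$.
Then $\DEC(S^n)$ is, up to weak equivalence, a direct factor of $\DEC(M)$.
For every $x \in \DEC(M)$ and every $l \geq 0$ with $n + l \equiv 0,1,2,4 \bmod 8$, we have $\pi_l(\DEC(M),x) \neq 0$.
\end{Kor}
\begin{proof}
The tangent bundle of $M$ is trivial over a $2$-skeleton $K$.
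Lemma~\ref{Lem:Common}, applied to the inclusion of $K$ and a constant map to $S^n$, gives a $2$-connected open embedding $O \to M$ and an open embedding $O \to S^n$.
For an open ball $O' \subseteq O$, the composition $\F(O') \to \F(O) \to \F(S^n)$ is a weak equivalence by Theorem~\ref{Thm:2conn}.
So $\F(S^n)$ is a retract of $\F(O) \simeq \F(M)$ as an infinite loop space, and hence a direct factor.

All components of an infinite loop space are equivalent, so it remains to treat $S^n$ with one base point.
For $l \geq 1$ we use the facts just recalled.
For $l = 0$ there is a simply connected spin $n$-manifold $M'$ with $\alpha(M') \neq 0$, and $\DEC(S^n) \simeq \DEC(M')$ is disconnected by \cite{G1}.
\end{proof}

Finally we turn to the question of \cite{GG}.
The subscript CMC denotes the subspace on which $\tr^g k$ is constant.

\begin{Kor} \label{Cor:CMC}
Let $M$ be a closed connected spin manifold of dimension $n \geq 6$.
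\begin{enumerate}
\item If $M$ has no psc metric, then for $l \geq 1$ no non-zero class in $\pi_l(\DEC(M))$ comes from $\DEC_\CMC(M)$.
\item Suppose that $M$ has a psc metric and no metric with a non-zero parallel spinor, as is the case for $S^n$ \cite{AG}.
Then neither $\DEC_\CMC(M) \to \DEC(M)$ nor $\WDEC_\CMC(M) \to \WDEC(M)$ is injective on all homotopy groups.
\end{enumerate}
\end{Kor}
\begin{proof}
In the first case $\tr k \neq 0$ on $\DEC_\CMC(M)$.
We can scale the trace-free part of $k$ to zero, then increase $|\tr k|$, and then contract the space of metrics.
So $\DEC_\CMC(M)$ consists of two contractible components.

In the second case, the Schrödinger--Lichnerowicz formula shows that $\Rinv(M)$ contains all metrics with $\scal \geq 0$.
Thus $(g,k) \mapsto (g, \tr k)$ maps $\WDEC_\CMC(M)$ to
\[
	\{(g,h) \mid h \neq 0 \text{ or } g \in \Rinv(M)\} \simeq S\Rinv(M).
\]
Its composition with $\Phi$ is homotopic to the suspension of the inclusion $\PSC(M) \to \Rinv(M)$.
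Choose classes $\xi_1, \xi_2 \in \pi_*(\PSC(M),g_0)$ of different positive degrees whose index differences have infinite order.
The rational Hurewicz map of $\Omega^{\infty+n+1}\KO$ is injective, so both classes are non-zero in $H_*(\Rinv(M);\Q)$.

Let $R$ be the component of $g_0$ in $\Rinv(M)$, so that $SR$ is a retract of $S\Rinv(M)$.
By the Bott--Samelson theorem, $H_*(\Omega SR;\Q)$ is the tensor algebra on $\widetilde H_*(R;\Q)$.
The adjoint of the Whitehead product $[S\xi_1,S\xi_2]$ maps, up to sign, to the graded commutator of the two homology classes, which is non-zero.
Hence $\Phi_*[S\xi_1,S\xi_2]$ is non-zero in $\WDEC_\CMC(M)$, and therefore also in $\DEC_\CMC(M)$.
By Theorem~\ref{Thm:Main} all Whitehead products vanish in $\DEC(M)$.
So this class is zero in $\DEC(M)$ and in $\WDEC(M)$.
\end{proof}

\appendix
\section{Energy and momentum along a graph in a static spacetime}
\begin{proof}[Proof of Lemma~\ref{Lem:Formula}]
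Put $W_\sigma = (1 - \sigma^2 p^2)^{1/2}$ and recall that $e^{mu} = \sigma^{-1}$.
We have
\[
	\dvol^{g_\sigma} = e^{nu} W_\sigma\, \dvol^\gamma, \qquad
	e_0 = \frac{\del_t + \sigma^2 \nabla f}{e^u \sigma W_\sigma}, \qquad
	N = \frac{e^u \sigma}{W_\sigma} (1 - Y(f)).
\]
In particular $e_0\, \dvol^{g_\sigma} = (\sigma^{-2} \del_t + \nabla f)\, \dvol^\gamma$.
We split $\cP_{\sigma,\Pi}(Y)$ into its parts of degree $0$, $1$ and $2$ in $P$, and write $\hat P = P - (\tr^{g_\sigma} P) g_\sigma$.

\emph{Degree $0$.}
By the Gauß--Codazzi equations, $N\rho + j(X) = \Ein^{\overline g}(e_0, \del_t + Y)$ for the pair $(g_\sigma, A_\sigma)$.
A static metric $\overline g = \tilde g - L^2 \upd t^2$ has $\Ein^{\overline g}(\del_t,\del_t) = \frac12 L^2 \scal^{\tilde g}$, no mixed components, and spatial part
\[
	\Ein^{\tilde g} - L^{-1}\left(\operatorname{Hess}^{\tilde g} L - (\Delta^{\tilde g} L) \tilde g\right).
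\]
Here $\tilde g = e^{2u} \gamma$ and $L = e^{-(n-2)u}$.
With the conformal change formulas, the second derivatives of $u$ cancel in the spatial part, and we get
\begin{align*}
	\Ein^{\overline g}(\del_t,\del_t) &= \sigma^2 \left( \tfrac12 \scal^\gamma + \Delta v - \tfrac\kappa2 \|\upd v\|^2 \right), \\
	\Ein^{\overline g}|_{TM} &= \Ein^\gamma - \kappa \left( \upd v^2 - \tfrac12 \|\upd v\|^2 \gamma \right).
\end{align*}
So the contribution of degree $0$ is
\[
	\tfrac12 \scal^\gamma + \Ein^\gamma(\nabla f, Y) + \Delta v - \tfrac\kappa2 (1 - Y(f)) \|\upd v\|^2 - \kappa\, Y(v)\, \upd f(\nabla v).
\]

\emph{Degree $1$.}
Extend $Y$ to a vector field that is independent of $t$, and put $Z = \del_t + Y$.
The restriction of $\frac12 \mathcal{L}_Z \overline g$ to the graph is $N A_\sigma + \frac12 \mathcal{L}_X g_\sigma$.
By \eqref{eq:CE}, the linear part of $N\rho + j(X)$ is, with respect to $g_\sigma$,
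\[
	-N \langle \hat P, A_\sigma \rangle + (\div \hat P)(X) = \div(\hat P(X)) - \langle \hat P, \tfrac12 \mathcal{L}_Z \overline g \rangle .
\]
On the graph we have $g_\sigma(X,-) = e^{2u}(\gamma(Y,-) - \sigma^2 \upd f)$ and, as $u + v = \kappa v$,
\[
	\tfrac12 \mathcal{L}_Z \overline g = e^{2u} \left( \tfrac12 \mathcal{L}_Y \gamma - \tfrac1m Y(v)\, \gamma - \kappa\, Y(v)\, \sigma^2 \upd f^2 \right).
\]
The divergence of a vector density does not depend on a metric.
So by \eqref{eq:Pi} the contribution of degree $1$ is
\[
	(\div \Pi)(Y) - \div\left(\sigma^2 \Pi(\nabla f)\right) + Y(v) \left( \tfrac1m \tr \Pi + \kappa \sigma^2 \Pi(\nabla f, \nabla f) \right).
\]

\emph{Degree $2$.}
With respect to $g_\sigma$, the quadratic part of $\rho$ is $-\frac12 (\|\hat P\|^2 - \frac1m (\tr \hat P)^2)$.
In a $\gamma$-orthonormal basis starting with $\nu$ we have $g_\sigma = e^{2u} \hat g$, where $\hat g = \operatorname{diag}(W_\sigma^2, 1, \dots, 1)$.
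The endomorphism associated with $\hat P$ is $e^{-nu} W_\sigma^{-1} \Pi \hat g$.
Writing $c = \tr \Pi - a$, we find
\begin{align*}
	\tr\left((\Pi \hat g)^2\right) - \tfrac1m (\tr \Pi \hat g)^2
	&= W_\sigma^4 a^2 + 2 W_\sigma^2 \|b\|^2 + \|\mathring\Pi\|^2 + \tfrac1m c^2 - \tfrac1m (W_\sigma^2 a + c)^2 \\
	&= W_\sigma^2\, E_\sigma(\Pi).
\end{align*}
After multiplication by $N e^{nu} W_\sigma$, the contribution of degree $2$ is $-\frac12 (1 - Y(f))\, \sigma^2 E_\sigma(\Pi)$.
The three contributions add up to \eqref{eq:P}.

Finally, let $\sigma \equiv 1$.
The formula for $N \dvol^g$ is contained in the first display.
From $P = \hat P - \frac1m (\tr^g \hat P) g$ we obtain
\[
	\tr^\gamma P = W^{-1} \left( W^4 a + c - \tfrac1m (W^2 a + c)(W^2 + m) \right) = -W \left( \tfrac1m \tr \Pi + \kappa p^2 a \right). \qedhere
\]
\end{proof}

\end{document}
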